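\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\alg}{\textsc{GibbsChoice}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Balanced Allocations: Tight Bounds for the\\ Heavily Loaded Case with Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the dynamic 2-choice allocation problem, an oblivious adversary inserts and deletes balls, keeping at most $m$ present at a time. Each new ball must be placed in one of two bins drawn at random from $[n]$, and it is never moved. Without deletions, the \textsc{Greedy} strategy has maximum load $m/n+\log_2\ln n+O(1)$ with high probability in $n$. Bansal and Kuszmaul showed that deletions destroy this guarantee, and gave a different strategy with maximum load $m/n+O(\log m)$.

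We show that the insertion-only bound can be recovered in full. For every $m$ and $n$, there is a strategy whose maximum load, at any given moment of an arbitrarily long sequence of operations, is $m/n+\log_2\ln n+O(1)$ with high probability in $n$. More generally, with any fixed number $d\ge2$ of choices and for every $z\ge1$, the maximum load is $m/n+\log_d\ln n+O(z)$ with probability $1-n^{-z}$. Both the leading constant and the linear dependence on $z$ are optimal. The same method gives maximum load $m/n+O(\beta^{-1}\log n)$ in the dynamic $(1+\beta)$-choice setting.
\end{abstract}

\section{Introduction}

Balls-into-bins processes are a basic model of randomized load balancing. Each ball is offered a few random bins out of $n$, and must be committed to one of them on arrival. If at most $m$ balls are present at a time, the \emph{overload} is the maximum bin load minus $m/n$, and the goal is to keep it small.

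\paragraph{Two choices without deletions.}
Azar, Broder, Karlin and Upfal \cite{ABKU99} analyzed the \textsc{Greedy} strategy, which puts each ball in the least loaded of $d\ge2$ random bins. For $m=n$ they proved that its overload is $\log_d\ln n+O(1)$, and that no online strategy does better. Berenbrink, Czumaj, Steger and V\"ocking \cite{BCSV06} later showed that the same bound holds, with high probability in $n$, however large $m$ is (see also \cite{TW14}).

\paragraph{Two choices with deletions.}
Suppose now that an oblivious adversary can also delete balls. The witness-tree analyses of Cole et al.\ \cite{CFM98} and V\"ocking \cite{Voc03} bound the overload of \textsc{Greedy} in this setting, the latter by $\log_d\ln n+O(m/n)$. This is tight for $m=\Theta(n)$, but it deteriorates as the bins fill up.

Bansal and Kuszmaul \cite{BK22} showed that the deterioration is real: on four bins, the adversary can drive \textsc{Greedy} to overload $\Omega(\sqrt m)$ with constant probability. They also designed a strategy, \textsc{ModulatedGreedy}, whose overload is $O(\log m)$ with high probability in $m$. Their strategy works in the \emph{insertion/deletion model}, in which every inserted ball has fresh random choices. To our knowledge, theirs has remained the best bound in this model for heavily loaded bins.

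\paragraph{Do deletions cost anything?}
This leaves a wide gap. For $m=n^2$, the known overload is $O(\log n)$ with deletions and $\log_2\ln n+O(1)$ without them. For larger $m$, the first bound keeps growing and the second does not. We show that, once $m$ is known to the strategy, deletions cost at most an additive constant.

\subsection{Results in the Insertion/Deletion Model}

\paragraph{The \alg{} algorithm.}
Our main result (Theorem~\ref{thm:main}) is a $d$-choice strategy that, at any given moment and for every $z\ge1$, has maximum load
\[
m/n+\log_d\ln n+O(z)
\]
with probability at least $1-n^{-z}$. The hidden constant depends only on $d$. No relation is assumed between $m$, $n$ and the number of operations. For $d=2$ and $m\ge n$, the overload compares with that of \cite{BK22} as follows.
\begin{center}
\begin{tabular}{l|l|l}
Failure probability & \textsc{ModulatedGreedy} & \alg{}\\ \hline
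$1/\poly(n)$ & $O(\log m)$ & $\log_2\ln n+O(1)$\\
$1/\poly(m)$ & $O(\log m)$ & $\log_2\ln n+O(\log m/\log n)$
\end{tabular}
\end{center}
Both new bounds are optimal up to the constants in the $O(\cdot)$ terms, even for sequences without deletions (Proposition~\ref{prop:lower}).

\paragraph{The approach.}
The closest earlier idea is the \emph{stone game} of \cite{BK22}. There, the bins of the present balls are distributed as a sample without replacement from an urn with $m/n+\Theta(\log m)$ copies of each bin, whatever the adversary does. We take from that work the principle of maintaining a distribution that the adversary cannot alter. An urn, however, imposes a hard capacity, which two random choices cannot always respect. The logarithmic slack is what makes such failures rare.

We use a Gibbs distribution on $[n]^m$, which has no hard capacity. Its coordinates record the bins of $m$ balls, some of which are only placeholders. An insertion resamples one placeholder coordinate from its conditional distribution. This is the standard heat-bath step of Glauber dynamics \cite{Gla63}, and it preserves the distribution exactly. The dynamic problem then reduces to a static one: find a distribution such that
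\begin{enumerate}
\item \emph{every} one-coordinate conditional distribution can be produced by selecting among $d$ random bins; and
\item the number of bins above a given height typically decays doubly exponentially.
\end{enumerate}
The first requirement limits how strongly a heavy bin may be avoided, and the second asks that it be avoided almost as strongly as possible. Our main technical contribution is a distribution that satisfies both.

\paragraph{Generalization and scope.}
In Section~\ref{sec:beta} we apply the method to the $(1+\beta)$-choice setting. We obtain overload $O(\beta^{-1}\log n)$ with high probability in $n$, where \cite{BK22} obtained $O(\beta^{-1}\log m)$ with high probability in $m$.

Like the basic version of \textsc{ModulatedGreedy}, our strategies are given $m$ and use global load information. Bansal and Kuszmaul also treat allocation on graphs, and a variant in which the overload is measured against the largest number of balls seen so far. We do not improve those two extensions. Nor do our results apply when deleted balls can be \emph{reinserted} with their old choices. In that model, \cite{BK22} prove a lower bound of $m^{\Omega(1)}$ on four bins for all strategies that ignore the identities of balls.

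\subsection{Other Related Work}

Small overload was already known under other relaxations of the problem. Berenbrink, Friedetzky, Kling and Nagel \cite{BFKN25} proved that \textsc{Greedy} has overload $\log\log n+O(1)$ in a heavily loaded process whose deletions are \emph{random}. Bender, Kuszmaul, Shi and Silver \cite{BKSS26} obtained overload $O(1)$ by \emph{moving} $O(\log\log(m/n))$ balls per operation in expectation. They too pad the system to $m$ balls with dummies.

For adversarial deletions without moves, the Iceberg scheme \cite{BCF23} uses three or more choices to achieve overload $O(\log\log n)+\tilde O(\sqrt{m/n})$, and it tolerates reinsertions. V\"ocking \cite{Voc03} showed that drawing the choices from disjoint groups of bins improves the constant in front of $\ln\ln n$; we consider only uniform choices. Other recent work studies stochastic removals on graphs \cite{OSZ26} and adaptive deletions of bins \cite{KSS26}.

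\subsection{Preliminaries}

There are $n\ge2$ bins, initially empty. An oblivious adversary fixes a sequence of insertions and deletions in which at most $m\ge1$ balls are ever present at once. Each deletion names a ball that is present. Each inserted ball receives $d$ independent uniform choices from $[n]$, independent of the past, and the strategy must place it in one of them. (In \cite{BK22} the two choices are distinct. As observed there, a strategy can then simulate independent choices, so our upper bounds hold under that convention too.) We treat $d\ge2$ as a constant.

A \emph{load vector} is an element $\ell\in\Z_{\ge0}^n$, and its \emph{size} is $|\ell|=\sum_k\ell_k$. We write $e_k$ for the $k$-th unit vector, and $\binom r\ell=r!/\prod_k\ell_k!$ when $|\ell|=r$. For $x\in[n]^r$, the load vector $\ell(x)$ counts the occurrences of each bin in $x$. For an integer $h$, define
\[
N_h(\ell)=|\{k:\ell_k\ge h\}|,\qquad
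M_h(\ell)=\sum_k\max\{\ell_k-h,0\}=\sum_{j>h}N_j(\ell).
\]
Thus $N_h$ counts the bins that reach height $h$, and $M_h$ counts the balls above that height. Both are nonincreasing in $h$, and for every integer $t\ge1$,
\begin{equation}\label{eq:basic}
N_{h+t}\le M_h/t\qquad\text{and}\qquad \max_k\ell_k\le h+M_h.
\end{equation}

\section{\alg{}: Optimal Overload for Any Number of Insertions/Deletions}\label{sec:main}

This section presents the algorithm and proves our main result.

\begin{theorem}\label{thm:main}
For every $d\ge2$ there is a constant $C_d$ such that the following holds for all $n\ge2$ and $m\ge1$. Consider any oblivious sequence of insertions/deletions on $n$ bins with at most $m$ balls present at a time, served by \alg{} with $d$ choices. At any given moment, and for every real $z\ge1$,
\[
\Pr\big[\text{some bin has load greater than } m/n+\log_d\ln n+C_d\,z\big]\le n^{-z}.
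\]
\end{theorem}

For $m\ge n$, we may take $z=\Theta(\log m/\log n)$ and apply a union bound. This shows that, with high probability in $m$, the overload is at most $\log_d\ln n+O(\log m/\log n)$ \emph{throughout} any sequence of $\poly(m)$ operations.

\subsection{The Algorithm}

The algorithm is specified by a positive function $F$ on load vectors. Define
\[
w_k(\ell)=\frac{F(\ell+e_k)}{F(\ell)},\qquad
W(\ell)=\sum_{k=1}^n w_k(\ell),\qquad
Z_r=\sum_{x\in[n]^r}F(\ell(x)),
\]
and let $\Pi$ be the distribution on $[n]^m$ given by $\Pi(x)=F(\ell(x))/Z_m$.

The algorithm keeps $m$ \emph{slots}. Slot $i$ always has a \emph{label} $X_i\in[n]$. It is either vacant or occupied by one ball, in which case that ball resides in bin $X_i$. The labels of vacant slots exist only in the algorithm's memory.

\begin{algorithm}[h]
\begin{algorithmic}
\Procedure{Initialize}{}
\State Sample $X=(X_1,\dots,X_m)$ from $\Pi$, and mark all slots vacant.
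\EndProcedure
\Procedure{Insert}{}
\State Let $i$ be the first vacant slot, and let $\ell$ be the load vector of the other $m-1$ labels.
\State Select one of the ball's choices so that, averaged over the choices,
\Statex \hspace{5em} each bin $k$ is selected with probability $w_k(\ell)/W(\ell)$.
\State Place the ball in the selected bin, set $X_i$ to that bin, and let the ball occupy slot $i$.
\EndProcedure
\Procedure{Delete}{}
\State Remove the ball and mark its slot vacant. Do not change any label.
\EndProcedure
\end{algorithmic}
\caption{The \alg{} strategy.}\label{alg:main}
\end{algorithm}

Call a distribution $p$ on $[n]$ \emph{realizable} if some randomized rule, given a ball's random choices, always selects one of them and selects each bin $k$ with overall probability $p_k$. The algorithm is well defined provided that $w(\ell)/W(\ell)$ is realizable for every $\ell$.

\paragraph{The weight function.}
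Set
\[
\mu=\lceil m/n\rceil,\qquad \theta=7/8,\qquad K=81d^2,\qquad
\psi(y)=\min\{1,\,8y/n\}^{d-1},
\]
and define
\begin{equation}\label{eq:F}
F(\ell)=\prod_{h\ge\mu}R_h(\ell),\qquad\text{where}\qquad
R_h(\ell)=\prod_{j=1}^{N_{h+1}(\ell)}\Big(\theta\,\psi\big(N_h(\ell)+Kj\big)\Big).
\end{equation}
Empty products equal $1$. Thus $F$ has one factor for each ball above height $\mu$, and every factor lies in $(0,\theta]$.

Each ingredient has its own purpose. The constant $\theta$ keeps most bins near height $\mu$. The function $\psi$ gives a ball at height $h+1$ a weight of order $(N_h/n)^{d-1}$, which mimics the rate at which \textsc{Greedy} creates such balls. Finally, adding a ball at height $h+1$ has a side effect: it increases the weights of all balls at height $h+2$. Without the shift $Kj$, this could multiply $F$ by nearly $e^{d-1}$, and ask for a bin to be selected more often than it is offered. The shift reduces this factor to $9/8$.

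\paragraph{Running time.}
Each insertion can be implemented by a maximum-flow computation on $n^d+n+2$ nodes (Lemma~\ref{lem:hall}). For the initialization, note that the probability under $\Pi$ of a profile $(N_1,\dots,N_m)$ with sum $m$ is proportional to
\[
\prod_{h\ge0}\binom{N_h}{N_{h+1}}(h+1)^{-N_{h+1}}\cdot\prod_{h\ge\mu}R_h .
\]
Each factor involves only two consecutive entries. The profile can therefore be sampled in expected time $\poly(m,n)$, by dynamic programming over the triples $(h,N_h,N_1+\dots+N_h)$. Given the profile, $X$ is obtained by permuting the bins and the slots uniformly at random.

\subsection{Analysis}

We first show that the adversary has no influence on the distribution of the labels. We then verify that the insertions are realizable, and finally bound the maximum load under $\Pi$.

\begin{lemma}[Stationarity]\label{lem:stationary}
Let $F$ be any positive function for which $w(\ell)/W(\ell)$ is always realizable. After any given number of operations of Algorithm~\ref{alg:main}, the vector $X$ has distribution $\Pi$, and each bin $k$ contains at most $\ell_k(X)$ balls.
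\end{lemma}
\begin{proof}
The slot that a ball occupies is determined by the sequence of operations, and does not depend on any random outcome. A vacant slot exists at each insertion because there are never more than $m$ balls.

We have $X\sim\Pi$ initially, and deletions do not change $X$. Consider an insertion, which uses some fixed slot $i$. Under $\Pi$, if the labels other than $X_i$ are given and have load vector $\ell$, then $X_i=k$ with probability
\[
\frac{F(\ell+e_k)}{\sum_jF(\ell+e_j)}=\frac{w_k(\ell)}{W(\ell)}.
\]
The ball's choices are independent of the past, so the new label has exactly this conditional distribution. The other labels are unchanged, and hence $X\sim\Pi$ afterwards. The last claim holds because the balls in bin $k$ occupy distinct slots with label $k$.
\end{proof}

\subsubsection{Realizing the insertions}

The following criterion is a standard consequence of the max-flow min-cut theorem.

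\begin{lemma}\label{lem:hall}
If a distribution $p$ on $[n]$ satisfies $p(S)\ge(|S|/n)^d$ for every $S\subseteq[n]$, then it is realizable with $d$ choices.
\end{lemma}
\begin{proof}
Join a source to each tuple in $[n]^d$ with capacity $n^{-d}$. Join each tuple to the bins it contains with infinite capacity, and join each bin $k$ to a sink with capacity $p_k$. Consider a finite cut, and let $S$ be the set of bins on its source side. All tuples outside $S^d$ lie on the sink side, so the capacity of the cut is at least $p(S)+1-(|S|/n)^d\ge1$.

There is thus a flow of value $1$, and it saturates all source and sink edges. Given a tuple of choices, select a bin with probability proportional to the flow that it receives from the tuple.
\end{proof}

For the rest of this section, $F$ is the function in \eqref{eq:F}.

\begin{lemma}\label{lem:weights}
For every load vector $\ell$ and every bin $k$, we have $\theta\,\psi(N_{\ell_k}(\ell))\le w_k(\ell)\le9/8$.
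\end{lemma}
\begin{proof}
Let $h=\ell_k$ and $N=N_{h+1}(\ell)$. Adding a ball to bin $k$ increases $N_{h+1}$ by one and changes no other $N_j$. Only $R_h$ and $R_{h+1}$ can be affected, so we may write $w_k(\ell)=ab$, where $a$ and $b$ account for these two changes.

If $h<\mu$ then $a=1$, and otherwise $a=\theta\,\psi(N_h+K(N+1))$. In both cases $\theta\,\psi(N_h)\le a\le1$.

If $h+1<\mu$ or $N=0$ then $b=1$. Otherwise,
\[
b=\prod_{j=1}^{N_{h+2}}\frac{\psi(N+1+Kj)}{\psi(N+Kj)}.
\]
For $y>0$ we have $1\le\psi(y+1)/\psi(y)\le(1+1/y)^{d-1}$. Since $N_{h+2}\le N$,
\[
0\le\ln b\le\sum_{j=1}^N\frac{d-1}{N+Kj}
\le\int_0^N\frac{d-1}{N+Kt}\,\mathrm{d}t
=(d-1)\frac{\ln(1+K)}{K}\le\frac{d-1}{\sqrt K}\le\frac19 .
\]
Hence $1\le b\le e^{1/9}\le9/8$.
\end{proof}

\begin{lemma}[Realizability]\label{lem:realizable}
For every load vector $\ell$, the distribution $w(\ell)/W(\ell)$ is realizable with $d$ choices. Moreover, $W(\ell)\ge n/2$.
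\end{lemma}
\begin{proof}
Fix a nonempty $S\subseteq[n]$, and write $\sigma=|S|/n$ and $w(S)=\sum_{k\in S}w_k(\ell)$. List the bins of $S$ in nonincreasing order of load. If $k$ is the $i$-th bin in the list, then $N_{\ell_k}\ge i$. By Lemma~\ref{lem:weights} and the monotonicity of $\psi$,
\[
w(S)\ge\theta\sum_{i=1}^{|S|}\psi(i)\ge\theta n\,I(\sigma),
\qquad\text{where}\quad I(\sigma)=\int_0^\sigma\min\{1,8u\}^{d-1}\,\mathrm{d}u .
\]
Note that $I(\sigma)\ge\sigma-1/8$. Taking $S=[n]$ gives $W(\ell)\ge(7/8)^2n\ge n/2$.

The ratio $I(\sigma)/\sigma^d=\int_0^1\min\{1/\sigma,8v\}^{d-1}\,\mathrm{d}v$ is nonincreasing in $\sigma$. It is therefore at least $2^dI(1/2)\ge3/2$ when $\sigma\le1/2$, and at least $I(1)\ge7/8$ when $\sigma\ge1/2$. In both cases $(1+\sigma)I(\sigma)\ge\frac{21}{16}\sigma^d$. Since $\frac78\cdot\frac{21}{16}\ge\frac98$, we obtain
\[
(1-\sigma^d)\,w(S)\ge(1-\sigma)(1+\sigma)\,w(S)\ge\tfrac98(1-\sigma)n\,\sigma^d\ge\sigma^d\,w([n]\setminus S),
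\]
where the last step uses the upper bound in Lemma~\ref{lem:weights}. Rearranging gives $w(S)\ge\sigma^dW(\ell)$, so Lemma~\ref{lem:hall} applies.
\end{proof}

Lemma~\ref{lem:realizable} holds even for extremely unbalanced load vectors. The algorithm thus has no failure event, which is why neither $m$ nor the number of operations enters the bound on the overload.

\subsubsection{The maximum load under the stationary distribution}

For a load vector $\ell$ of size $r$, let
\[
\pi_r(\ell)=\binom r\ell\frac{F(\ell)}{Z_r}.
\]
Each $\pi_r$ is a probability distribution, and $\pi_m$ is the distribution of $\ell(X)$ for $X\sim\Pi$. The function $F$, including its parameter $\mu$, is the same for all $r$. All probabilities below refer to $\ell\sim\pi_m$.

We begin by showing that only $O(n)$ balls lie above height $\mu$.

\begin{lemma}[Base case]\label{lem:bulk}
For every $L\ge0$, we have $\Pr[M_\mu\ge80n+16L]\le e^{-L}$.
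\end{lemma}
\begin{proof}
Let $\ell^*$ be a load vector of size $m$ whose entries all lie in $\{\lfloor m/n\rfloor,\mu\}$. It maximizes $\binom m\ell$, and $F(\ell^*)=1$. So every $\ell$ of size $m$ satisfies
\[
\pi_m(\ell)\le\frac{\pi_m(\ell)}{\pi_m(\ell^*)}\le F(\ell)\le\theta^{M_\mu(\ell)}\le e^{-M_\mu(\ell)/8}.
\]
It also satisfies $\sum_k|\ell_k-\mu|=2M_\mu(\ell)+n\mu-m\le2M_\mu(\ell)+n$. Therefore
\[
\E\big[e^{M_\mu/16}\big]\le\sum_{|\ell|=m}e^{-M_\mu(\ell)/16}
\le e^{n/32}\Big(\sum_{j\in\Z}e^{-|j|/32}\Big)^n\le\big(65e^{1/32}\big)^n\le e^{5n}.
\]
Markov's inequality completes the proof.
\end{proof}

The next lemma says that if few bins reach height $h$, then far fewer balls lie above it. Set $A=16(K+1)$.

\begin{lemma}[One layer]\label{lem:layer}
Let $h\ge\mu$ be an integer, let $N>0$ be real, and put $q=(AN/n)^{d-1}$. If $\lambda\ge1$ and $\lambda q\le1/2$, then for every $t>0$,
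\[
\Pr[N_h\le N\text{ and }M_h\ge t]\le\lambda^{-t}e^{2\lambda qN}.
\]
\end{lemma}
\begin{proof}
If $N<1$ the event is empty, so assume that $N\ge1$. Let $\ell$ have size $m$, with $N_h(\ell)\le N$ and $M_h(\ell)=s$. Define its truncation $\ell'$ by $\ell'_k=\min\{\ell_k,h\}$, so that $|\ell'|=m-s$. We compare $\pi_m(\ell)$ with $\pi_{m-s}(\ell')$ one term at a time.
\begin{itemize}
\item Since $h+1\ge m/n$, we have $\binom m\ell\big/\binom{m-s}{\ell'}\le m^s/(h+1)^s\le n^s$.
\item Truncation preserves $N_j$ for $j\le h$, so $F(\ell)/F(\ell')=\prod_{j\ge h}R_j(\ell)$. This is a product of $s$ factors, each at most $\psi((K+1)N)\le q/2$.
\item By Lemma~\ref{lem:realizable}, $Z_{r+1}=\sum_{x\in[n]^r}F(\ell(x))W(\ell(x))\ge(n/2)Z_r$ for every $r$. Hence $Z_{m-s}/Z_m\le(2/n)^s$.
\end{itemize}
Multiplying these bounds gives $\pi_m(\ell)\le q^s\pi_{m-s}(\ell')$.

The vector $\ell$ is recovered from $\ell'$ by distributing $s$ balls among the bins with $\ell'_k=h$, of which there are at most $\lfloor N\rfloor$. So each $\ell'$ arises from at most $\binom{\lfloor N\rfloor+s-1}{s}$ vectors $\ell$. As $\pi_{m-s}$ has total mass one,
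\[
\Pr[N_h\le N\text{ and }M_h=s]\le\binom{\lfloor N\rfloor+s-1}{s}q^s .
\]
Multiplying by $\lambda^s$ and summing over $s\ge0$, we get
\[
\E\big[\lambda^{M_h}\mathbf 1_{N_h\le N}\big]\le(1-\lambda q)^{-\lfloor N\rfloor}\le e^{2\lambda qN}.
\]
The lemma follows from Markov's inequality.
\end{proof}

We can now run a layered induction in the manner of \cite{ABKU99}, applied to the single distribution $\pi_m$. For $n\ge3$, define
\[
\alpha_i=\frac{e^{-d^i}}{12A},\qquad
h_0=\mu+\lceil96/\alpha_0\rceil,\qquad
H=h_0+\lfloor\log_d\ln n\rfloor .
\]
Note that $H\le m/n+\log_d\ln n+O(1)$.

\begin{lemma}[Layered induction]\label{lem:induction}
For $n\ge3$ and $L\ge1$, we have $\Pr[M_H>96L]\le(\log_d\ln n+2)e^{-L}$.
\end{lemma}
\begin{proof}
If $L\ge n$, this follows from Lemma~\ref{lem:bulk} because $M_H\le M_\mu$. Assume that $L<n$. Then Lemma~\ref{lem:bulk} and \eqref{eq:basic} give
\begin{equation}\label{eq:start}
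\Pr[N_{h_0}>\alpha_0n]\le\Pr[M_\mu>96n]\le e^{-L}.
\end{equation}
Apply Lemma~\ref{lem:layer} with $h=h_0+i$, $N=\alpha_in$ and $\lambda=e$. Here $q=(A\alpha_i)^{d-1}\le1/12$ and $q\alpha_i\le\alpha_{i+1}/12$, so $\lambda q\le1/2$ and $2\lambda qN\le\alpha_{i+1}n/2$. It follows that
\begin{equation}\label{eq:step}
\Pr[N_{h_0+i}\le\alpha_in\text{ and }M_{h_0+i}\ge t]\le e^{-t/2}
\qquad\text{for all }t\ge\alpha_{i+1}n.
\end{equation}

Let $i^*$ be the least $i\ge0$ with $\alpha_{i+1}n\le2L$. We have $i^*\le\lfloor\log_d\ln n\rfloor$, since $d^{i+1}\ge\ln n$ implies $\alpha_{i+1}n\le1$. Use \eqref{eq:step} with $t=\alpha_{i+1}n$ for each $i<i^*$, and with $t=2L$ for $i=i^*$. Each of these $i^*+1$ events has probability at most $e^{-L}$.

Suppose that none of them occurs, and that $N_{h_0}\le\alpha_0n$. Since $N_{h+1}\le M_h$, induction gives $N_{h_0+i}\le\alpha_in$ for all $i\le i^*$. Then $M_H\le M_{h_0+i^*}<2L$. A union bound with \eqref{eq:start} proves the lemma.
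\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:stationary} and~\ref{lem:realizable}, it suffices to bound $\max_k\ell_k$ for $\ell\sim\pi_m$. Let $n_0$ be a sufficiently large constant depending only on $d$.

If $n<n_0$, apply Lemma~\ref{lem:bulk} with $L=z\ln n$. With probability at least $1-n^{-z}$,
\[
\max_k\ell_k\le\mu+M_\mu\le m/n+1+80n_0+16z\ln n_0 .
\]
As $\log_d\ln n\ge-1$ and $z\ge1$, this is within the claimed bound for a suitable $C_d$.

Now let $n\ge n_0$. Put $N=192\ln n$ and $H'=H+\lceil z\rceil$. By \eqref{eq:basic} and Lemma~\ref{lem:induction} with $L=2z\ln n$,
\[
\Pr[N_{H'}>N]\le\Pr[M_H>192z\ln n]\le(\log_d\ln n+2)\,n^{-2z}.
\]
Apply Lemma~\ref{lem:layer} once more, at height $H'$ and with $\lambda=\sqrt n$. Since $q=O((\ln n)/n)$ and $n\ge n_0$, we have $\lambda q\le1/2$ and $2\lambda qN\le1$. Hence
\[
\Pr[N_{H'}\le N\text{ and }M_{H'}\ge4z]\le e\cdot n^{-2z}.
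\]
The two probabilities sum to at most $(\log_d\ln n+2+e)n^{-2z}\le n^{-z}$. Outside these events,
\[
\max_k\ell_k\le H'+4z\le m/n+\log_d\ln n+5z+O(1).\qedhere
\]
\end{proof}

\subsection{Tightness of the Bound}

Each of the two terms in the overload is known to be necessary. The $\log_d\ln n$ term goes back to \cite{ABKU99,BCSV06}, and Bansal and Kuszmaul \cite{BK22} obtain an overload of $\Omega(\log m/\log n)$ with probability $1/\poly(m)$ from a final run of unlucky balls. Here we check that the two effects add. We use the following form of the first, which is proved in Appendix~\ref{app:lower} for completeness.

\begin{lemma}\label{lem:lower}
Suppose that $r\ge n/2$ balls are inserted using any $d$-choice strategy. With probability at least $1/2$, some bin has load at least $r/n+\log_d\ln n-8$.
\end{lemma}

\begin{proposition}\label{prop:lower}
Let $m\ge n\ge2$, and suppose that $m$ balls are inserted using any $d$-choice strategy. For every integer $0\le t\le m/2$, with probability at least $\frac12n^{-dt}$, some bin has load at least
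\[
m/n+\log_d\ln n+t/2-8 .
\]
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:lower} to the first $m-t$ insertions, and let $k$ be a fullest bin at that point. Conditioned on the past, the remaining $t$ balls have all of their choices equal to $k$ with probability $n^{-dt}$. If both events occur, bin $k$ ends with load at least $(m-t)/n+\log_d\ln n-8+t$. Finally, $t-t/n\ge t/2$.
\end{proof}

For $2\le z\le m$, taking $t=\lfloor(z-2)/d\rfloor$ shows that every strategy has overload at least $\log_d\ln n+z/(2d)-9$ with probability greater than $n^{-z}$. This matches Theorem~\ref{thm:main}, up to an additive constant and the coefficient of $z$.

\section{Generalization to the $(1+\beta)$-Choice Process}\label{sec:beta}

In the $(1+\beta)$-choice setting of Peres, Talwar and Wieder \cite{PTW15}, each ball gets two random choices with probability $\beta$, and one otherwise. For fixed $\beta<1$ and without deletions, they showed that the overload of \textsc{Greedy} in the heavily loaded case is $\Theta(\beta^{-1}\log n)$. A simpler weight function gives the same upper bound with deletions.

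\begin{theorem}\label{thm:beta}
Let $0<\beta\le1$. In the insertion/deletion model with $n$ bins and at most $m$ balls present at a time, there is a $(1+\beta)$-choice strategy with the following guarantee. At any given moment and for every $0<\delta<1$, with probability at least $1-\delta$, the maximum load is at most
\[
m/n+1+4\beta^{-1}\ln(en/\delta).
\]
\end{theorem}

\subsection{The Algorithm}

Set $\gamma=\beta/2$, $T=2/\gamma$ and $b=\lceil m/n+T\rceil$. We run Algorithm~\ref{alg:main} with
\[
F(\ell)=(1-\gamma)^{M_b(\ell)},
\]
and define $w_k$, $W$, $Z_r$, $\Pi$ and $\pi_r$ from this function. Call bin $k$ \emph{heavy} if $\ell_k\ge b$ and \emph{light} otherwise, and let $\sigma=N_b(\ell)/n$. Heavy bins have $w_k=1-\gamma$ and light bins have $w_k=1$, so $W=n(1-\gamma\sigma)$.

The selection rule is explicit. The ball takes its first choice, with one exception: if that bin is heavy and the ball has a second choice that is light, it switches with probability $\eta=1/(2(1-\gamma\sigma))\le1$. A given light bin is then selected with probability $(1+\beta\eta\sigma)/n=1/W$. A given heavy bin is selected with probability $(1-\beta\eta(1-\sigma))/n=(1-\gamma)/W$. So $w/W$ is realizable, and Lemma~\ref{lem:stationary} applies.

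\subsection{Algorithm Analysis}

As in Lemma~\ref{lem:layer}, we compare $\pi_m$ with $\pi_{m-s}$. The penalty on heavy bins is now small, so we need a sharper estimate of $Z_{m-s}/Z_m$. We use a theorem of Walkup \cite{Wal76}: if $(u_j)_{j\ge0}$ and $(v_j)_{j\ge0}$ are positive log-concave sequences, then their binomial convolution $\big(\sum_j\binom rju_jv_{r-j}\big)_{r\ge0}$ is log-concave.

\begin{lemma}\label{lem:ratio}
For $1\le r\le m$, we have $Z_{r-1}/Z_r\le(1+\gamma/2)/n$.
\end{lemma}
\begin{proof}
The sequence $(Z_r)$ is the $n$-fold binomial convolution of the log-concave sequence $u_j=(1-\gamma)^{\max\{j-b,0\}}$. By Walkup's theorem, $Z_{r-1}/Z_r$ is nondecreasing in $r$, so it suffices to treat $r=m$.

Let $X\sim\Pi$, let $\ell=\ell(X)$, and let $\ell'$ be the load vector of $X_1,\dots,X_{m-1}$. Write $\nu=(m-1)/n$ for the average entry of $\ell'$. The coordinates of $X$ are exchangeable, so $\E[\ell_{X_m}]=\E[\sum_k\ell_k^2]/m\ge m/n$. Hence $\E[\ell'_{X_m}-\nu]\ge-1$.

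On the other hand, given $\ell'$, the label $X_m$ has distribution $w(\ell')/W(\ell')$, and
\[
\sum_kw_k(\ell')(\ell'_k-\nu)=-\gamma\sum_{k:\,\ell'_k\ge b}(\ell'_k-\nu)\le-\gamma TN_b(\ell')=-T\big(n-W(\ell')\big).
\]
Dividing by $W(\ell')$ and taking expectations gives $\E[n/W(\ell')]\le1+1/T=1+\gamma/2$.

Finally, $(X_1,\dots,X_{m-1})$ equals a given $x$ with probability $F(\ell(x))W(\ell(x))/Z_m$. Therefore $\E[1/W(\ell')]=Z_{m-1}/Z_m$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beta}]
Fix a bin $k$ and an integer $s\ge1$. If $|\ell|=m$ and $\ell_k\ge b+s$, then
\[
F(\ell)=(1-\gamma)^sF(\ell-se_k)\qquad\text{and}\qquad\binom m\ell\le n^s\binom{m-s}{\ell-se_k}.
\]
By Lemma~\ref{lem:ratio},
\[
\pi_m(\ell)\le\big((1-\gamma)(1+\gamma/2)\big)^s\pi_{m-s}(\ell-se_k)\le e^{-\beta s/4}\,\pi_{m-s}(\ell-se_k).
\]
Summing over $\ell$ and then over $k$ gives $\Pr[\max_k\ell_k\ge b+s]\le ne^{-\beta s/4}$. For $s=\lceil4\beta^{-1}\ln(n/\delta)\rceil$, this probability is at most $\delta$, and $b+s-1\le m/n+1+4\beta^{-1}\ln(en/\delta)$. Lemma~\ref{lem:stationary} transfers the bound to the actual loads.
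\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:lower}}\label{app:lower}

We follow the round-by-round argument of \cite{ABKU99}, starting from a height that depends on the state. Let $u=\lfloor n/2\rfloor$, and condition on the outcome of the first $r-u$ insertions. Put $a=\lfloor(r-u)/n\rfloor-1$, so that $a\ge-1$ and $a\ge r/n-5/2$. At this point,
\[
\sum_{j\ge1}N_{a+j}=M_a\ge(r-u)-an\ge n .
\]
We can therefore fix some $j\ge1$ with $N_{a+j}\ge2^{-j}n$. Define
\[
J=\max\Big\{0,\Big\lfloor\log_d\frac{\ln n}{16j}\Big\rfloor\Big\}.
\]
Then $J\ge\log_d\ln n-j-5$, so it suffices to show that some bin reaches load $a+j+J$ with probability at least $1/2$. If $J=0$, this has already happened. Assume that $J\ge1$, which implies $\ln n\ge32$ and $2^J\le\ln n$.

Set $x_0=2^{-j}$ and $x_i=x_{i-1}^d/2^{d+i+3}$. For $1\le i\le J$,
\[
\log_2(1/x_i)\le d^i\Big(j+\sum_{s\ge1}(d+s+3)d^{-s}\Big)\le d^i(j+7)\le8jd^i\le\tfrac12\ln n,
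\]
and so $x_in\ge\sqrt n$.

Form consecutive rounds $i=1,\dots,J$ from the last $u$ insertions, with $\lfloor n/2^{i+1}\rfloor\ge n/2^{i+2}$ insertions in round $i$. These lengths sum to at most $u$. The \emph{target} of round $i$ is that $N_{a+j+i}\ge x_in$. Loads never decrease, so a target that has been met remains met.

Let $h=a+j+i-1$, and suppose that $N_h\ge x_{i-1}n$ when round $i$ begins. Until the target is met, at least $(x_{i-1}-x_i)n\ge x_{i-1}n/2$ bins have load exactly $h$. A ball whose choices all lie among these bins increases $N_{h+1}$, whatever the strategy does.

Call an insertion \emph{good} if it increases $N_{h+1}$ or if the target has already been met. Given the past, each insertion of the round is good with probability at least $(x_{i-1}/2)^d$. The number of good insertions thus dominates a binomial random variable with mean at least $2x_in$. By a Chernoff bound, it is less than $x_in$ with probability at most $e^{-x_in/4}\le e^{-\sqrt n/4}$. Otherwise the target is met.

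All $J$ targets are therefore met with probability at least $1-Je^{-\sqrt n/4}\ge1/2$. In that case some bin has load at least $a+j+J$. \qed

{\small
\begin{thebibliography}{ABKU99}

\bibitem[ABKU99]{ABKU99}
Y.~Azar, A.~Z. Broder, A.~R. Karlin, and E.~Upfal.
Balanced allocations. \emph{SIAM Journal on Computing}, 29(1):180--200, 1999.

\bibitem[BCF$^+$23]{BCF23}
M.~A. Bender, A.~Conway, M.~Farach-Colton, W.~Kuszmaul, and G.~Tagliavini.
Tiny pointers. In \emph{SODA}, 2023.

\bibitem[BCSV06]{BCSV06}
P.~Berenbrink, A.~Czumaj, A.~Steger, and B.~V\"ocking.
Balanced allocations: The heavily loaded case. \emph{SIAM Journal on Computing}, 35(6):1350--1385, 2006.

\bibitem[BFKN25]{BFKN25}
P.~Berenbrink, T.~Friedetzky, P.~Kling, and L.~Nagel.
Balls and bins and the infinite process with random deletions. arXiv:2510.14798, 2025.

\bibitem[BK22]{BK22}
N.~Bansal and W.~Kuszmaul.
Balanced allocations: The heavily loaded case with deletions. In \emph{FOCS}, 2022. arXiv:2205.06558.

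\bibitem[BKSS26]{BKSS26}
M.~A. Bender, W.~Kuszmaul, E.~Shi, and R.~Silver.
History-independent load balancing. arXiv:2602.11953, 2026.

\bibitem[CFM$^+$98]{CFM98}
R.~Cole, A.~Frieze, B.~M. Maggs, M.~Mitzenmacher, A.~W. Richa, R.~Sitaraman, and E.~Upfal.
On balls and bins with deletions. In \emph{RANDOM}, 1998.

\bibitem[Gla63]{Gla63}
R.~J. Glauber.
Time-dependent statistics of the Ising model. \emph{Journal of Mathematical Physics}, 4(2):294--307, 1963.

\bibitem[KSS26]{KSS26}
H.~Kaplan, S.~Sapir, and U.~Stemmer.
Load balancing under adaptive bin deletions. In \emph{APPROX/RANDOM}, 2026. arXiv:2607.06211.

\bibitem[OSZ26]{OSZ26}
S.~Olesker-Taylor, T.~Sauerwald, and L.~Zanetti.
Graphical balanced allocations with removals. In \emph{AofA}, 2026.

\bibitem[PTW15]{PTW15}
Y.~Peres, K.~Talwar, and U.~Wieder.
Graphical balanced allocations and the $(1+\beta)$-choice process. \emph{Random Structures \& Algorithms}, 47(4):760--775, 2015.

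\bibitem[TW14]{TW14}
K.~Talwar and U.~Wieder.
Balanced allocations: A simple proof for the heavily loaded case. In \emph{ICALP}, 2014.

\bibitem[V\"oc03]{Voc03}
B.~V\"ocking.
How asymmetry helps load balancing. \emph{Journal of the ACM}, 50(4):568--589, 2003.

\bibitem[Wal76]{Wal76}
D.~W. Walkup.
P\'olya sequences, binomial convolution and the union of random sets. \emph{Journal of Applied Probability}, 13(1):76--85, 1976.

\end{thebibliography}
}
\end{document}
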